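\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}

\begin{document}

\title{Bochner--Riesz means for arbitrary convex bodies in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bochner--Riesz means of order $\lambda>3|\frac1p-\frac12|-\frac12$ associated with an arbitrary convex body in $\R^3$ are bounded on $L^p$, for $1<p\le\frac43$ and $4\le p<\infty$. No smoothness or curvature is assumed. For smooth convex bodies we prove the corresponding result in every dimension, with no finite type hypothesis. The condition on $\lambda$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a compact convex set with the origin in its interior, and let
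$$\rho(\xi)=\inf\{t>0:\xi\in t\Omega\}.$$
We study the Bochner--Riesz operator
$$\widehat{S^\lambda_\Omega f}(\xi)=(1-\rho(\xi))_+^\lambda\widehat f(\xi),\qquad\lambda>0.$$
Put
$$\lambda(p)=d\Big|\frac1p-\frac12\Big|-\frac12.$$
When $\Omega$ is a ball, $S_\Omega^\lambda$ can be bounded on $L^p$ only if $\lambda>\lambda(p)$, see \cite{He}. The basic problem for general $\Omega$ is whether the ball is the worst case. In other words, does $\lambda>\lambda(p)$ remain sufficient when the boundary has flat points, edges, or irregularly distributed curvature?

In the plane the answer is yes. This was proved for the disc by Carleson and Sj\"olin \cite{CS}, for smooth boundaries by Sj\"olin \cite{Sj}, and for all convex domains by Seeger and Ziesler \cite{SZ}.

In higher dimensions the known results require some regularity. If the boundary is smooth with nonvanishing Gaussian curvature, the Stein--Tomas theorem gives the sharp exponent for $p\ge\frac{2(d+1)}{d-1}$ and in the dual range, see \cite[Chapter IX]{St}. Iosevich, Sawyer and Seeger \cite{ISS} obtained it for $p\ge4$ when the boundary is smooth and of finite line type. For smooth surfaces in $\R^3$ one may also appeal to the decoupling theorem of Li and Yang \cite{LY}. We know of no sharp estimate with $1<p<\infty$ that covers all convex bodies in some dimension $d\ge3$, or all smooth ones in some dimension $d\ge4$. Interpolating between $L^2$ and $L^\infty$ cannot go below $\lambda=(d-1)|\frac1p-\frac12|$. For $d=3$ and $p=4$ this is $\frac12$, while $\lambda(4)=\frac14$.

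Our main theorem settles the three dimensional problem in the whole Stein--Tomas range.

\begin{theorem}\label{main1}
Let $\Omega\subset\R^3$ be any compact convex set with the origin in its interior. If $1<p\le\frac43$ or $4\le p<\infty$, and $\lambda>\lambda(p)$, then
$$\|S_\Omega^\lambda f\|_p\lesssim\|f\|_p.$$
\end{theorem}

In all dimensions we can remove the finite type hypothesis from \cite{ISS}.

\begin{theorem}\label{main2}
Let $d\ge2$, and assume that the convex body $\Omega\subset\R^d$ has $C^\infty$ boundary. If $1<p\le\frac43$ or $4\le p<\infty$, and $\lambda>\lambda(p)$, then
$$\|S_\Omega^\lambda f\|_p\lesssim\|f\|_p.$$
\end{theorem}

The ball shows that the condition on $\lambda$ cannot be relaxed in either theorem. In high dimensions the smoothness assumption in Theorem \ref{main2} cannot be dropped, see Section \ref{final}. We do not obtain the sharp exponent for $\frac43<p<4$.

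The general scheme goes back to Fefferman \cite{Fe} and C\'ordoba \cite{Cor}. The part of the multiplier at distance $\delta$ from the boundary is cut into cells. The sum over the cells is controlled in $L^4$ by a square function, and the square function is controlled by a maximal operator on $L^2$. For the ball, the cells are congruent and point in separated directions. For a general convex body they have arbitrary shapes and orientations. What survives is their number, which is at most about $\delta^{-(d-1)/2}$.

The idea we take from Demeter \cite{Dem} is that, in $L^2$, the number is all one needs. Up to logarithms, the maximal operator along $N$ arbitrary directions in $\R^3$ obeys the same bound as the one along $N$ separated directions. In Section \ref{rel} we pass from $N$ directions to $N$ arbitrary convex sets, by choosing a random direction in each set. The other ingredient is an incidence bound for sums of two cells, which enters through Plancherel's theorem just as the count of directions in a strip does in \cite{Dem}. In Section \ref{pairs} we reduce it to counting the cells of a convex body of one dimension less.

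Throughout, $B$ is the closed unit ball and $\|m\|_{M_p}$ is the $L^p$ norm of the operator with Fourier multiplier $m$. After a dilation we may assume that
\begin{equation}\label{round}
B\subset\Omega\subset C_0B.
\end{equation}
The letter $\epsilon$ denotes an arbitrarily small positive number. Implicit constants may depend on $\epsilon$, $d$, $C_0$ and the exponents.

\section{Relation with the directional maximal function}\label{rel}

Write
$$\alpha=\frac{d-2}{2(d-1)}.$$
We will use the following theorem. It is due to Katz \cite{Ka} for $d=2$, to Demeter \cite{Dem} for $d=3$, and to Di Plinio and Parissis \cite{DP} for $d\ge4$.

\begin{theorem}\label{directions}
Let $\Sigma\subset S^{d-1}$ be any set of at most $N$ unit vectors. Then
$$\Big\|\max_{v\in\Sigma}\int_{-1/2}^{1/2}|w(x+tv)|\,dt\Big\|_2\lesssim N^{\alpha+\epsilon}\|w\|_2.$$
\end{theorem}

By scaling, the same bound holds for averages over centered segments of any fixed length. For a set $K$ we write
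$$w_K(x)=\frac1{|K|}\int_K|w(x+y)|\,dy.$$

\begin{lemma}\label{bodies}
Let $K_1,\dots,K_N$ be convex bodies symmetric about the origin, such that $rB\subset K_i\subset LrB$ for some $r>0$ and $L\ge2$. Then
$$\|\max_iw_{K_i}\|_2\lesssim N^{\alpha+\epsilon}\log L\,\|w\|_2.$$
\end{lemma}

\begin{proof}
Let $r_i(v)$ be the radial function of $K_i$. Then $d\nu_i=\frac{r_i(v)^d}{d|K_i|}dv$ is a probability measure on $S^{d-1}$. Polar coordinates give
$$w_{K_i}(x)\le d\int_{S^{d-1}}\frac1{2r_i(v)}\int_{-r_i(v)}^{r_i(v)}|w(x+tv)|\,dt\,d\nu_i(v).$$
Choose $v_1,\dots,v_N$ independently, with $v_i$ distributed according to $\nu_i$. A maximum of expectations is at most the expectation of the maximum. By Minkowski's inequality it therefore suffices to estimate
$$\Big\|\max_i\frac1{2r_i(v_i)}\int_{-r_i(v_i)}^{r_i(v_i)}|w(x+tv_i)|\,dt\Big\|_2$$
for each fixed choice of the $v_i$. Round each $r_i(v_i)$ up to a power of $2$. Only $O(\log L)$ lengths occur, and Theorem \ref{directions} applies to each of them.
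\end{proof}

To handle rough multipliers we need a version that allows translations.

\begin{lemma}\label{shifted}
Let $D_1,\dots,D_N$ be ellipsoids centered at the origin, with $B\subset D_i\subset LB$, and let $R\ge1$. Define
$$w_i=\sum_{k\ge0}2^{-k}w_{2^kD_i},\qquad W(x)=\max_i\sup_{y\in x+RD_i}w_i(y).$$
Then
$$\|W\|_2\lesssim R^{d/2}N^\alpha(NRL)^\epsilon\|w\|_2.$$
\end{lemma}

\begin{proof}
Let $\mathcal N$ be a $1$-net of the sphere of radius $R$, with $O(R^{d-1})$ points. For $a\in\mathcal N$ put $K_a=[-a,a]+2B$. Then $|K_a|\lesssim R$ and $B\subset K_a\subset3RB$. Each ball $b+B$ with $b\in RB$ is contained in some $K_a$.

Write $D_i=U_iB$, with $U_i$ linear. If $y\in x+RD_i$, then $y+2^kD_i\subset x+2^kU_iK_a$ for some $a$. Hence
$$W\lesssim R\sum_{k\ge0}2^{-k}\max_{i,a}w_{2^kU_iK_a}.$$
For each $k$, the maximum involves $O(NR^{d-1})$ bodies, which contain $2^kB$ and lie in $3RL2^kB$. Apply Lemma \ref{bodies}, and note that $1+(d-1)\alpha=d/2$.
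\end{proof}

\section{The decomposition of an annulus}\label{cells}

For a convex body $D\subset\R^n$ and an interior point $x$, let
$$M_D(x)=(D-x)\cap(x-D).$$
This is the Macbeath region at $x$ (see \cite{Mac}), translated to the origin. Thus $v\in M_D(x)$ if and only if $x\pm v\in D$. We recall its basic stability property.

\begin{lemma}\label{stable}
Let $0<t<1$ and $v\in tM_D(x)$. Then
$$(1-t)M_D(x)\subset M_D(x+v)\subset(1+t)M_D(x).$$
If $\varphi\ge0$ is concave on $D$, then $(1-t)\varphi(x)\le\varphi(x+v)\le(1+t)\varphi(x)$.
\end{lemma}

\begin{proof}
We have $x\pm v/t\in D$. All four assertions follow from the convex combinations
$$x+v\pm(1-t)y=(1-t)(x\pm y)+t(x+v/t),$$
$$x\pm\frac y{1+t}=\frac{x+v\pm y}{1+t}+\frac{t(x-v/t)}{1+t},$$
with $y=0$ for the assertions about $\varphi$.
\end{proof}

The next lemma counts Macbeath regions. Bounds of this kind are known in the theory of polytope approximation, see \cite{AAFM}. We include a short proof. It uses the gradient map of the logarithmic Laplace transform, a device we borrow from Klartag \cite{Kl}.

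\begin{lemma}\label{volume}
Let $n\ge1$, and let $D\subset\R^n$ be a convex body with $B\subset D\subset C_0B$. For $0<\delta\le\frac12$ we have
$$\int_{(1-\delta)D}\frac{dx}{|M_D(x)|}\lesssim\delta^{-\frac{n-1}2}\log\frac1\delta.$$
The same bound holds, with a constant depending only on $n$, for every convex body $D$ that is symmetric about the origin.
\end{lemma}

\begin{proof}
The integral is invariant under linear maps, so the second statement follows from the first and John's theorem.

Let $h$ be the support function of $D$, and let $P(x)$ be the polar body of $D-x$. The gauge of $P(x)$ is $y\mapsto h(y)-x\cdot y$. Therefore
$$Z(x):=\int_{\R^n}e^{x\cdot y-h(y)}dy=n!\,|P(x)|.$$
The polar of $M_D(x)$ is the convex hull of $P(x)\cup-P(x)$, which lies in $P(x)-P(x)$. By John's theorem and the Rogers--Shephard inequality,
\begin{equation}\label{mahler}
\frac1{|M_D(x)|}\lesssim|P(x)-P(x)|\lesssim Z(x).
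\end{equation}

Let $\Phi=\log Z$. Then $\nabla\Phi(x)$ and $\nabla^2\Phi(x)$ are the mean and the covariance matrix of the probability density
$$q_x(y)=Z(x)^{-1}e^{x\cdot y-h(y)}.$$
In particular $\Phi$ is strictly convex, so $\nabla\Phi$ is injective. By Chebyshev's inequality, half of the mass of $q_x$ lies in an ellipsoid of volume $O((\det\nabla^2\Phi(x))^{1/2})$. Since $q_x\le Z(x)^{-1}$, this gives
$$Z(x)^2\lesssim\det\nabla^2\Phi(x).$$
If $x\in(1-s)D$, then $h(y)-x\cdot y\ge sh(y)\ge s|y|$. The mean of $h(y)-x\cdot y$ with respect to $q_x$ equals $n$, so $|\nabla\Phi(x)|\le n/s$. The change of variables formula now gives
$$\int_{(1-s)D}Z^2\lesssim\int_{(1-s)D}\det\nabla^2\Phi\lesssim s^{-n}.$$
For $s\le\frac12$, the shell $(1-s)D\setminus(1-2s)D$ has volume $O(s)$. By the Cauchy--Schwarz inequality, the integral of $Z$ over this shell is $O(s^{-(n-1)/2})$. Sum over dyadic $s\in[\delta/2,1/2]$ and use \eqref{mahler}.
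\end{proof}

We return to $\Omega$, and write $M=M_\Omega$. From now on $\delta$ is small in terms of $d$ and $C_0$. Define the annulus
$$\A_\delta=\{\xi:\delta/2\le1-\rho(\xi)\le2\delta\}.$$
By \eqref{round}, $(1-\rho(\xi))B\subset M(\xi)\subset C_0B$ for $\xi$ in the interior of $\Omega$.

Let $\eta=(96\sqrt d\,C_0)^{-1}$. Choose a maximal family of points $\xi_\theta\in\A_\delta$, $\theta\in\Theta$, such that the sets $\xi_\theta+\eta M(\xi_\theta)$ are pairwise disjoint. By John's theorem there are ellipsoids $E_\theta=A_\theta B$, with $A_\theta$ linear, such that
$$3\eta M(\xi_\theta)\subset E_\theta\subset3\eta\sqrt d\,M(\xi_\theta).$$
We call the sets
$$\theta(j)=\xi_\theta+jE_\theta,\qquad1\le j\le4,$$
the cells. They have the following properties.

\begin{enumerate}
\item[(C1)] We have $c\delta B\subset E_\theta\subset\frac1{32}B$ for some $c\gtrsim1$. If $\xi\in\theta(4)$, then $\delta/4\le1-\rho(\xi)\le3\delta$ and $E_\theta\subset M(\xi)\subset CE_\theta$.
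\item[(C2)] The cells $\theta(1)$ cover $\A_\delta$.
\item[(C3)] Each $\theta(4)$ meets $O(1)$ cells $\theta'(4)$. For these, $E_{\theta'}\subset CE_\theta$.
\item[(C4)] $\#\Theta\lesssim\delta^{-(d-1)/2}\log\frac1\delta$.
\end{enumerate}

Indeed, $4E_\theta\subset\frac1{8C_0}M(\xi_\theta)$, so (C1) follows from Lemma \ref{stable} with $\varphi=1-\rho$. If $\xi\in\A_\delta$, then by maximality $\xi+\eta M(\xi)$ meets some $\xi_\theta+\eta M(\xi_\theta)$. Lemma \ref{stable} gives $M(\xi)\subset2M(\xi_\theta)$, so $\xi-\xi_\theta\in3\eta M(\xi_\theta)$. This is (C2). If $\theta'(4)$ meets $\theta(4)$, then $E_\theta$ and $E_{\theta'}$ are comparable, by (C1). The corresponding sets $\xi_{\theta'}+\eta M(\xi_{\theta'})$ are disjoint, have volume $\sim|E_\theta|$, and lie in $\xi_\theta+CE_\theta$. This gives (C3). Finally, the integral of $|M(\xi)|^{-1}$ over each $\theta(1)$ is $\gtrsim1$. So (C4) follows from (C1), (C3) and Lemma \ref{volume}.

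The normalized coordinate on the cell $\theta$ is
$$\zeta_\theta(\xi)=A_\theta^{-1}(\xi-\xi_\theta).$$
Fix a smooth function $0\le\beta\le1$, equal to $1$ on $B$ and supported in $2B$. Order $\Theta$ arbitrarily, and put
$$\chi_\theta=\beta(\zeta_\theta)\prod_{\theta'<\theta}(1-\beta(\zeta_{\theta'})).$$
By (C2), $\sum_\theta\chi_\theta=1$ on $\A_\delta$. The functions $\zeta\mapsto\chi_\theta(\xi_\theta+A_\theta\zeta)$ are supported in $2B$. By (C3), their derivatives of each order are bounded uniformly in $\theta$ and $\delta$.

\section{Counting pairs of cells}\label{pairs}

In this section we prove the reverse square function estimate.

\begin{proposition}\label{reverse}
If $\widehat{f_\theta}$ is supported in $\theta(3)$ for each $\theta\in\Theta$, then
$$\Big\|\sum_\theta f_\theta\Big\|_4\lesssim\delta^{-\frac{d-2}8-\epsilon}\Big\|\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}\Big\|_4.$$
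\end{proposition}

We split $\Theta$ into $O(1)$ families, in each of which the directions of the points $\xi_\theta$ make an angle at most $(4C_0)^{-1}$ with a fixed unit vector. It suffices to treat one such family $\Theta_0$. After a rotation, the unit vector is $e_d$. Write $\xi=(\xi',\xi_d)$. By (C1), if $\theta\in\Theta_0$ and $\xi\in\theta(4)$, then $|\xi'|\le\frac12$ and $\xi_d>0$.

For $y\in\R^{d-1}$ with $|y|\le1$, let
$$\gamma(y)=\max\{t:(y,t)\in\Omega\}.$$
The function $\gamma$ is concave and takes values in $[0,C_0]$. On $|y|\le\frac34$ it is larger than $\frac12$, and has Lipschitz constant at most $4C_0$. Define the depth
$$u(\xi)=\gamma(\xi')-\xi_d.$$
Then
\begin{equation}\label{inside}
|\xi'|\le\tfrac34\ \text{ and }\ 0\le u(\xi)\le\tfrac12\quad\Longrightarrow\quad\xi\in\Omega,
\end{equation}
since such a point lies between $(\xi',0)$ and $(\xi',\gamma(\xi'))$. We also have
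\begin{equation}\label{depth}
\delta/4\le u(\xi)\lesssim\delta,\qquad\xi\in\theta(4),\ \theta\in\Theta_0.
\end{equation}
The lower bound holds because $1=\rho(\xi+u(\xi)e_d)\le\rho(\xi)+u(\xi)$. For the upper bound, note that $\xi/\rho(\xi)$ lies on the graph of $\gamma$, within $O(\delta)$ of $\xi$.

\begin{lemma}\label{overlap}
For each $z\in\R^d$, the number $n(z)$ of pairs $\theta_1,\theta_2\in\Theta_0$ with $z\in\theta_1(3)+\theta_2(3)$ satisfies
$$n(z)\lesssim\delta^{-\frac{d-2}2}\log\frac1\delta.$$
\end{lemma}

\begin{proof}
Assume $n(z)>0$. For each such pair, the set
$$Q=\theta_1(4)\cap(z-\theta_2(4))$$
contains a translate of $E_{\theta_1}\cap E_{\theta_2}$. By (C1), for $\xi\in Q$ we have
$$|M(\xi)\cap M(z-\xi)|\lesssim|E_{\theta_1}\cap E_{\theta_2}|\le|Q|.$$
By (C3), the sets $Q$ have bounded overlap. If $Y$ is their union, it follows that
\begin{equation}\label{integral}
n(z)\lesssim\int_Y\frac{d\xi}{|M(\xi)\cap M(z-\xi)|}.
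\end{equation}

We compare this with an integral in $\R^{d-1}$. Let
$$H(y)=\gamma(y)+\gamma(z'-y)-z_d,$$
$$D=\{y\in\R^{d-1}:|y|\le\tfrac34,\ |z'-y|\le\tfrac34,\ H(y)\ge0\}.$$
The set $D$ is convex and symmetric about $z'/2$, and $D_0=D-z'/2$ lies in the unit ball. For $\xi\in Y$, \eqref{depth} gives
$$H(\xi')=u(\xi)+u(z-\xi)\sim\delta.$$
Since $H$ is Lipschitz and $|\xi'|,|z'-\xi'|\le\frac12$, the set $D$ contains a ball of radius $\sim\delta$ centered at $\xi'$. Therefore
\begin{equation}\label{deep}
\xi'-z'/2\in(1-c\delta)D_0,\qquad\xi\in Y,
\end{equation}
for some $c\gtrsim1$. We claim that
\begin{equation}\label{claim}
|M(\xi)\cap M(z-\xi)|\gtrsim\delta\,|M_D(\xi')|,\qquad\xi\in Y.
\end{equation}

Fix $\xi\in Y$, and let $H_0=H(\xi')$. By concavity, there are vectors $a_1,a_2$ and convex functions $b_1,b_2\ge0$ vanishing at $0$ such that
$$\gamma(\xi'+v)=\gamma(\xi')+a_1\cdot v-b_1(v),$$
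$$\gamma(z'-\xi'-v)=\gamma(z'-\xi')+a_2\cdot v-b_2(v).$$
If $v\in M_D(\xi')$, then for both choices of sign
$$0\le H(\xi'\pm v)=H_0\pm(a_1+a_2)\cdot v-b_1(\pm v)-b_2(\pm v).$$
Thus $|(a_1+a_2)\cdot v|\le H_0$ and $b_1(v)+b_2(v)\le2H_0$. By convexity, for $0<\kappa<1$ and $v\in\kappa M_D(\xi')$ we get
\begin{equation}\label{small}
|(a_1+a_2)\cdot v|\le\kappa H_0,\qquad b_1(v)+b_2(v)\le2\kappa H_0.
\end{equation}
Consider the set
$$G=\{(v,a_1\cdot v+t):v\in\kappa M_D(\xi'),\ |t|\le\kappa\delta\}.$$
For $\omega=(v,a_1\cdot v+t)\in G$ we have
$$u(\xi+\omega)=u(\xi)-b_1(v)-t,$$
$$u(z-\xi-\omega)=u(z-\xi)+(a_1+a_2)\cdot v-b_2(v)+t.$$
If $\kappa$ is a small enough constant, \eqref{depth} and \eqref{small} show that both quantities lie in $[0,\frac12]$. By \eqref{inside}, $\xi+\omega$ and $z-\xi-\omega$ belong to $\Omega$. Since $G=-G$, this means that $G\subset M(\xi)\cap M(z-\xi)$, and \eqref{claim} follows.

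By \eqref{depth}, each vertical line meets $Y$ in a set of length $O(\delta)$. Combining \eqref{integral}, \eqref{deep} and \eqref{claim}, we find
$$n(z)\lesssim\int_{(1-c\delta)D_0}\frac{dy}{|M_{D_0}(y)|}.$$
It remains to apply Lemma \ref{volume} to the symmetric body $D_0$, with $n=d-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reverse}]
The Fourier transform of $f_{\theta_1}f_{\theta_2}$ is supported in $\theta_1(3)+\theta_2(3)$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
$$\Big\|\sum_{\theta\in\Theta_0}f_\theta\Big\|_4^4=\Big\|\sum_{\theta_1,\theta_2\in\Theta_0}f_{\theta_1}f_{\theta_2}\Big\|_2^2\le\sup_zn(z)\,\Big\|\sum_{\theta\in\Theta_0}|f_\theta|^2\Big\|_2^2.$$
Now use Lemma \ref{overlap}.
\end{proof}

\section{Multipliers restricted to an annulus}\label{annulus}

In this section $\Omega$ is still an arbitrary convex body in $\R^d$. Fix a smooth function $\tilde\beta$, equal to $1$ on $2B$ and supported in $3B$. We first consider multipliers whose pieces oscillate at frequency at most $R$ in the normalized coordinates.

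\begin{proposition}\label{onescale}
Let $R\ge1$. For $\theta\in\Theta$, let $g_\theta$ be a Schwartz function whose inverse Fourier transform is supported in $RB$. Assume that
$$\sum_\theta|g_\theta(\zeta_\theta(\xi))|^2\le a^2,\qquad\xi\in\R^d.$$
Then
$$\Big\|\sum_\theta\tilde\beta(\zeta_\theta)g_\theta(\zeta_\theta)\Big\|_{M_4}\lesssim a\,R^{\frac d4+\epsilon}\,\delta^{-\frac{d-2}4-\epsilon}.$$
\end{proposition}

\begin{proof}
Let $D_\theta=(A_\theta^{T})^{-1}B$ be the ellipsoid dual to $E_\theta$. By (C1), $B\subset D_\theta\subset C\delta^{-1}B$. Let $T_\theta$ be the operator with multiplier $g_\theta(\zeta_\theta)$. Its kernel is supported in $RD_\theta$, and
\begin{equation}\label{bessel}
\sum_\theta\|T_\theta F\|_2^2\le a^2\|F\|_2^2.
\end{equation}
The kernel $\phi_\theta$ of the multiplier $\tilde\beta(\zeta_\theta)$ satisfies
$$|\phi_\theta|\lesssim\sum_{k\ge0}2^{-k}\frac{1_{2^kD_\theta}}{|2^kD_\theta|}.$$
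Put $f_\theta=\phi_\theta*T_\theta f$. By Proposition \ref{reverse}, it suffices to prove that
\begin{equation}\label{forward}
\Big\|\sum_\theta|f_\theta|^2\Big\|_2\lesssim a^2R^{\frac d2+\epsilon}\delta^{-\frac{d-2}4-\epsilon}\|f\|_4^2.
\end{equation}

Let $w\ge0$ with $\|w\|_2=1$. Define $w_\theta$ and $W$ as in Lemma \ref{shifted}, using the ellipsoids $D_\theta$. Since $|f_\theta|^2\lesssim|\phi_\theta|*|T_\theta f|^2$,
$$\sum_\theta\int|f_\theta|^2w\lesssim\sum_\theta\int|T_\theta f|^2w_\theta=\int_0^\infty\sum_\theta\int_{\{w_\theta>\tau\}}|T_\theta f|^2\,dy\,d\tau.$$
We now localize \eqref{bessel} to the level sets of $W$, in the spirit of the Carleson measure arguments in \cite{ADHPR}. If $w_\theta(y)>\tau$, then $W>\tau$ on $y+RD_\theta$. For such $y$ we therefore have
$$T_\theta f(y)=T_\theta(f1_{\{W>\tau\}})(y).$$
The function $f1_{\{W>\tau\}}$ does not depend on $\theta$. So \eqref{bessel} gives
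$$\sum_\theta\int|f_\theta|^2w\lesssim a^2\int_0^\infty\int_{\{W>\tau\}}|f|^2\,dx\,d\tau=a^2\int|f|^2W\le a^2\|f\|_4^2\|W\|_2.$$
By Lemma \ref{shifted} and (C4),
$$\|W\|_2\lesssim R^{\frac d2+\epsilon}\delta^{-\frac{d-1}2\alpha-\epsilon}=R^{\frac d2+\epsilon}\delta^{-\frac{d-2}4-\epsilon}.$$
Taking the supremum over $w$ proves \eqref{forward}.
\end{proof}

Next we sum over $R$. Let $\sigma$ be an even Schwartz function with $\int\sigma=1$, whose inverse Fourier transform is supported in $B$ and is constant on $\frac12B$. Put $\sigma_R(\zeta)=R^d\sigma(R\zeta)$, and
$$g^{(1)}=g*\sigma,\qquad g^{(R)}=g*(\sigma_R-\sigma_{R/2}),\quad R=2,4,8,\dots$$
For a continuous compactly supported function $g$, define the Besov type norm
$$\|g\|_{X_s}=\sup_R\big(R^s\|g^{(R)}\|_\infty+R^{d/2}\|g^{(R)}\|_2\big).$$

\begin{proposition}\label{multiplier}
Let $s>d/4$ and $4\le p<\infty$. Let $m$ be continuous and supported in $\A_\delta$, and put
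$$m_\theta(\zeta)=(\chi_\theta m)(\xi_\theta+A_\theta\zeta).$$
Then
$$\|m\|_{M_p}\lesssim\delta^{-\lambda(p)-\epsilon}\max_\theta\|m_\theta\|_{X_s}.$$
\end{proposition}

\begin{proof}
We may assume that $\|m_\theta\|_{X_s}\le1$ for all $\theta$, and that $\epsilon<s-d/4$. Then $\|m_\theta\|_\infty\lesssim1$. Let $R_0\sim\delta^{-\epsilon}$ be a power of $2$. Put
$$g_{\theta,R_0}=m_\theta*\sigma_{R_0},\qquad g_{\theta,R}=m_\theta^{(R)}\quad\text{for dyadic }R>R_0.$$
Since $m_\theta$ is supported in $2B$, we have the uniformly convergent expansion
$$m=\sum_{R\ge R_0}\mu_R,\qquad\mu_R=\sum_\theta\tilde\beta(\zeta_\theta)g_{\theta,R}(\zeta_\theta).$$
The inverse Fourier transform of $g_{\theta,R}$ is supported in $RB$, and
\begin{equation}\label{pieces}
\|g_{\theta,R}\|_\infty\lesssim(R_0/R)^s,\qquad\|g_{\theta,R}\|_2\lesssim(R_0/R)^{d/2}.
\end{equation}

For $|\zeta|\ge3$ and every $J$, the decay of $\sigma$ gives $|g_{\theta,R}(\zeta)|\lesssim_JR^{-J}$. Each $\xi$ lies in $O(1)$ cells $\theta(3)$, and $\#\Theta\lesssim\delta^{-d}\lesssim R^{d/\epsilon}$. Choosing $J$ large, we get
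$$\sum_\theta|g_{\theta,R}(\zeta_\theta(\xi))|^2\lesssim(R_0/R)^{2s}.$$
By Proposition \ref{onescale},
\begin{equation}\label{L4}
\|\mu_R\|_{M_4}\lesssim\delta^{-\frac{d-2}4-O(\epsilon)}R^{\frac d4+\epsilon-s}.
\end{equation}

By the Cauchy--Schwarz inequality and \eqref{pieces}, the inverse Fourier transform of $g_{\theta,R}$ has $L^1$ norm $O(R_0^{d/2})$. This norm is unchanged by affine substitutions, so (C4) gives
\begin{equation}\label{Linfty}
\|\mu_R\|_{M_\infty}\lesssim\delta^{-\frac{d-1}2-O(\epsilon)}.
\end{equation}
We interpolate between \eqref{L4} and \eqref{Linfty}. Since
$$\frac4p\cdot\frac{d-2}4+\Big(1-\frac4p\Big)\frac{d-1}2=\lambda(p),$$
the result is
$$\|\mu_R\|_{M_p}\lesssim\delta^{-\lambda(p)-O(\epsilon)}R^{-\frac4p(s-\frac d4-\epsilon)}.$$
This is summable over dyadic $R$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

By duality, we may assume that $4\le p<\infty$. A dyadic partition of unity in the variable $1-\rho$ gives
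\begin{equation}\label{dyadic}
(1-\rho)_+^\lambda=F_0(\rho)+\sum_{k\ge k_0}2^{-k\lambda}F(2^k(1-\rho)).
\end{equation}
Here $k_0$ is a large constant, $F\in C_c^\infty((\frac12,2))$, and $F_0\in C_c^\infty((-1,1))$. The function
$$m^\delta=F\Big(\frac{1-\rho}\delta\Big)$$
is supported in $\A_\delta$. Both theorems will follow once we show that $\|F_0(\rho)\|_{M_p}<\infty$, and that
\begin{equation}\label{goal}
\|m^\delta\|_{M_p}\lesssim\delta^{-\lambda(p)-\epsilon}.
\end{equation}

In the normalized coordinates,
$$m^\delta_\theta(\zeta)=\chi_\theta(\xi_\theta+A_\theta\zeta)\,F(-\psi_\theta(\zeta)),\qquad\psi_\theta(\zeta)=\frac{\rho(\xi_\theta+A_\theta\zeta)-1}\delta.$$
The function $\psi_\theta$ is convex. By (C1), $|\psi_\theta|\le3$ on $4B$.

\subsection{Arbitrary convex bodies in $\R^3$}

Here convexity alone provides enough regularity.

\begin{lemma}\label{regular}
Let $d=3$. Let $\psi$ be a bounded convex function on $4B$, let $G\in C_c^\infty(\R)$, and let $\chi$ be smooth and supported in $2B$. Then $g=\chi G(\psi)$ satisfies $\|g\|_{X_1}\lesssim1$. The constant depends only on $\|\psi\|_\infty$, $\|G\|_{C^2}$ and $\|\chi\|_{C^2}$.
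\end{lemma}

\begin{proof}
A bounded convex function on $4B$ is Lipschitz on $3B$. So $g$ is Lipschitz, and $\|g^{(R)}\|_\infty\lesssim R^{-1}$.

Write $\Delta_y^2g(\zeta)=g(\zeta+y)-2g(\zeta)+g(\zeta-y)$. For $|y|\le\frac14$ this function is supported in $\frac94B$. By Taylor's formula, on that ball we have
$$|\Delta_y^2g|\lesssim\Delta_y^2\psi+|y|^2,$$
where $\Delta_y^2\psi\ge0$ by convexity. Let $\chi_0\ge0$ be smooth, equal to $1$ on $\frac94B$ and supported in $3B$. Then
$$\int_{\frac94B}\Delta_y^2\psi\le\int\chi_0\,\Delta_y^2\psi=\int\psi\,\Delta_y^2\chi_0\lesssim|y|^2.$$
Hence $\|\Delta_y^2g\|_1\lesssim|y|^2$, and this is trivially true for $|y|>\frac14$ too. Also $\|\Delta_y^2g\|_\infty\lesssim|y|$. It follows that $\|\Delta_y^2g\|_2\lesssim|y|^{3/2}$.

For $R\ge2$ the function $\sigma_R-\sigma_{R/2}$ is even and has mean zero. Therefore
$$\|g^{(R)}\|_2=\frac12\Big\|\int\Delta_y^2g\,(\sigma_R-\sigma_{R/2})(y)\,dy\Big\|_2\lesssim R^{-3/2}.$$
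For $R=1$ we use that $\|g\|_2\lesssim1$.
\end{proof}

The lemma gives $\|m_\theta^\delta\|_{X_1}\lesssim1$, uniformly in $\theta$ and $\delta$. Since $1>\frac34$, Proposition \ref{multiplier} proves \eqref{goal}.

The lemma also applies to $g(\zeta)=F_0(\rho(C_0\zeta))$, which is supported in $B$. We get $\|g^{(R)}\|_{M_2}\lesssim R^{-1}$ and $\|g^{(R)}\|_{M_\infty}\lesssim R^{3/2}\|g^{(R)}\|_2\lesssim1$. Thus $\|g^{(R)}\|_{M_p}\lesssim R^{-2/p}$. Summing over $R$ shows that $\|F_0(\rho)\|_{M_p}<\infty$. This proves Theorem \ref{main1}.

\subsection{Smooth convex bodies in $\R^d$}

Now $\rho$ is smooth away from the origin, and constants may depend on its derivatives. Since $\rho$ is homogeneous, $F_0(\rho)$ satisfies the hypotheses of the Mikhlin multiplier theorem.

By (C1) we have $\|A_\theta\|\le1$, and $\theta(4)$ stays away from the origin. Hence $\|\psi_\theta\|_{C^J(4B)}\lesssim_J\delta^{-1}$ for every $J$. We combine this with $|\psi_\theta|\le3$, using the interpolation inequality for derivatives. For $J>d$,
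$$\|\psi_\theta\|_{C^d(3B)}\lesssim_J\|\psi_\theta\|_{L^\infty(4B)}^{1-d/J}\|\psi_\theta\|_{C^J(4B)}^{d/J}\lesssim_J\delta^{-d/J}.$$
Taking $J$ large and using the chain rule, we find
$$\|m_\theta^\delta\|_{X_d}\lesssim\|m_\theta^\delta\|_{C^d}\lesssim\delta^{-\epsilon}.$$
Proposition \ref{multiplier}, with $s=d$, proves \eqref{goal}. This completes the proof of Theorem \ref{main2}.

\section{Final remarks}\label{final}

The constant in Theorem \ref{main1} depends on $\Omega$ only through the number $C_0$ in \eqref{round}. In particular, it is uniform over all polytopes satisfying \eqref{round}, whatever their number of faces.

Interpolating \eqref{goal} at $p=4$ with the trivial $L^2$ bound shows that, for the bodies in Theorems \ref{main1} and \ref{main2}, $S_\Omega^\lambda$ is bounded on $L^p$ when
$$\frac43<p<4,\qquad\lambda>(d-2)\Big|\frac1p-\frac12\Big|.$$
For $d\ge3$ we do not expect this to be sharp.

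The estimates in Sections \ref{cells}--\ref{annulus} hold for every convex body in every dimension. The restriction $d=3$ in Theorem \ref{main1} comes only from the limited regularity of $\rho$, and some such restriction is needed. Consider the cylinder
$$\Omega=\{|\xi'|\le1,\ |\xi_d|\le1\}.$$
The restriction of its multiplier to the hyperplane $\xi_d=\frac12$ is $(1-\max(|\xi'|,\frac12))_+^\lambda$. For every $\lambda>0$, this has a Bochner--Riesz singularity of order $1$ on the sphere $|\xi'|=\frac12$ in $\R^{d-1}$. By de Leeuw's theorem and the necessary condition for the ball, boundedness on $L^p(\R^d)$ forces
$$(d-1)\Big|\frac1p-\frac12\Big|-\frac12<1.$$
So for $d\ge7$, no value of $\lambda$ makes this operator bounded on $L^4$. We do not know what happens on $L^4$ for arbitrary convex bodies when $4\le d\le6$.

It would be interesting to extend Theorem \ref{main1} to $3\le p<4$, which for the ball is the remaining range of the Bochner--Riesz conjecture. Lemmas \ref{bodies} and \ref{shifted} have obvious $L^q$ analogues. An approach along the present lines would need sharp $L^q$ bounds for arbitrary sets of directions with $2<q\le3$, a problem raised in \cite{Dem}. It would also need a reverse square function estimate below $L^4$.

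\end{document}
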